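\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\calclayout
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{propn}[equation]{Proposition}

\begin{document}

\title[The Weyl energy of five-manifolds]{Gluing necks and the infimum of the Weyl energy on five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Summary}
In dimension $n\geq 4$ a Riemannian metric $g$ is locally conformally flat exactly when its Weyl tensor $W$ vanishes, and the \emph{Weyl energy}
\[
\E(g)=\int_X |W(g)|^{n/2}\,dv_g
\]
is a conformally invariant measure of how far it is from being so. In 1985 O.~Kobayashi \cite{Ko} posed the problem of determining
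\[
\nu(X)=\inf_g \E(g)
\]
for a closed manifold $X$. This paper solves the problem in dimension five: \emph{$\nu(X)=0$ for every closed $5$-manifold}. No assumption is made on the fundamental group or on orientability. The construction is local, and it gives more. On a compact $5$-manifold with boundary, any metric can be altered away from the boundary so that its energy becomes arbitrarily small. The precise statements are in \S\ref{main}.

Kobayashi proved that $\nu$ is subadditive under connected sum, that it vanishes in the presence of a free circle action, and that it is positive if some Pontryagin number is non-zero. Most later work concerns dimension four, where the energy is quadratic and is tied to self-duality by the signature formula \cite{AHS}. There one has the lower bounds of Gursky \cite{G} and LeBrun \cite{L} for special conformal classes, and the minimizers produced by the gluing theorems of Donaldson--Friedman \cite{DF}, Floer \cite{F}, Taubes \cite{T1} and Kovalev--Singer \cite{KS}.

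In dimension five, the cases of $\nu=0$ that we know from the literature come from conformally flat metrics, from collapse with bounded curvature \cite{CG}, and from connected sums of these. Collapse covers many simply connected $5$-manifolds \cite{PP}, but it cannot occur when the simplicial volume is positive. As far as we know, $\nu$ had not been determined for the product of a hyperbolic surface with a hyperbolic $3$-manifold, or for the compact quotients of $SL_3(\R)/SO_3$.

Our theorem has two immediate consequences. The Weyl energy of a closed $5$-manifold has no minimizers other than conformally flat metrics. Also, every closed $5$-manifold carries metrics of unit volume whose Weyl tensor is uniformly as small as we wish. We do not settle Kobayashi's problem in dimensions six and higher.

\subsection{Strategy}
We start from the idea on which \cite{F} and \cite{KS} are built. A punctured ball is conformally a half-cylinder, so a connected sum is a join along a cylindrical neck, and the effect of the join is governed by the linearized Weyl operator on the cylinder. In those papers the analysis is used to solve an equation. Here it is used to compare energies.

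Near a point where $W\neq0$ we delete two very small balls and join their boundaries by a neck. This saves the energy of the balls, but it costs something to make the metrics match. Since the exponent $5/2$ exceeds $2$, the cost contains a positive term of the same order as the saving, and no choice of scale removes it. The \emph{main estimate} says that the cost is at most $11/12$ of the saving, whatever the value of $W$ at the point.

The neck adds a summand $S^1\times S^4$ to the manifold. We remove it by surgery on a circle, and show that this surgery can be done at arbitrarily small cost. The two operations together lower the energy of a small ball by a definite fraction without changing its topology. A covering argument then lowers the total energy by a definite fraction, and the process can be repeated.

\subsection{Contents}
\begin{quote}
\S\ref{prelim}: The linearized Weyl operator is introduced, together with the algebra of Weyl tensors that we need.

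\S\ref{linear}: This operator is computed on the cylinder, the main estimate is proved, and a model handle is built.

\S\ref{surgery}: Surgery on a circle is carried out with small energy.

\S\ref{nonlinear}: The model handle is glued into a given manifold and then cancelled.

\S\ref{main}: The main theorems are stated and proved.
\end{quote}

\subsection{Attributions}
The scheme of lowering a curvature integral by a fixed factor, through many small connected sums, is the first step of Taubes's theorem \cite{T1}. The work closest to \S\ref{linear} is that of Malchiodi and Malizia \cite{MM1,MM2}, who lower the four-dimensional Weyl energy by connected sums, including sums with conformally flat manifolds. They follow the treatment of the Willmore energy by Bauer and Kuwert \cite{BK}. In all these constructions the topology changes. The description of a surgery region as a product of hyperbolic space and a sphere is familiar from the Yamabe problem \cite{ADH}. Products of cusped hyperbolic manifolds with a circle are used as conformally flat building blocks in \cite{T2}. We close up our cusps by Berger's collapse of the Hopf fibration, in the manner of \cite{CG}.

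\section{Conformal preliminaries}\label{prelim}

From now on the dimension is five, and `conformally flat' means locally so. We write $\E(g;U)$ for the energy of $g$ in a subset $U$. In an orthonormal frame, $R_{1212}$ is a sectional curvature, and the squared norm of a tensor is the sum of the squares of all its components. The euclidean metric is $\delta$, the open ball of radius $r$ about $0\in\R^5$ is $B_r$, and $v$ is the volume of $B_1$. Thus $S^4$ has volume $5v$.

\subsection{The linearized operator}
For a small $g$-symmetric endomorphism $h$ of the tangent bundle put $g_h=g((1+h)\,\cdot,\cdot)$. The conformal class of $g_h$ depends only on $h$ and the conformal class of $g$. If $g$ is conformally flat, define
\[
Dh=\frac{d}{d\tau}\Big|_{\tau=0}W(g_{\tau h}).
\]
The density $|Dh|^{5/2}dv_g$ is unchanged by conformal rescaling of $g$, so we omit the measure when integrating it.

The Weyl tensor is a smooth function of the $2$-jet of the metric. Hence if $K$ is compact and $k_\lambda$ is bounded in $C^2(K)$, then
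\begin{equation}\label{expand}
\E(g_{\lambda^2h+\lambda^3k_\lambda};K)=\lambda^5\Big(\int_K|Dh|^{5/2}+o(1)\Big)\qquad\text{as }\lambda\to0 .
\end{equation}

On $\R^5$ we identify symmetric endomorphisms with symmetric $2$-tensors by means of $\delta$. A pull-back of $\delta$ is flat, so $D(\mathcal L_\xi\delta)=0$ for every vector field $\xi$.

\subsection{Algebraic Weyl tensors}
Let $A$ be an algebraic Weyl tensor on $\R^5$, that is, a trace-free tensor with the symmetries of a curvature tensor. Put
\[
H_{\alpha\beta}(x)=A_{\alpha\mu\beta\nu}x^\mu x^\nu,\qquad h_A=-\tfrac13H .
\]
The tensor $H$ is symmetric and trace-free, it annihilates $x$, and it is invariant under $x\mapsto -x$. Its components are harmonic polynomials. The tensor $h_A$ is the quadratic term, in normal coordinates, of a metric with curvature $A$ at the origin, and
\begin{equation}\label{DhA}
Dh_A=A\quad\text{on all of }\R^5 .
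\end{equation}
We shall use the two polynomials
\[
a(x)=|H(x)|^2,\qquad w(x)=|b(x)|^2,\qquad\text{where }b_{\alpha\beta\gamma}(x)=x^\mu A_{\mu\alpha\beta\gamma}.
\]

\subsubsection{Decomposition relative to a direction}
Fix $\omega\in S^4$ and an orthonormal frame $e_0=\omega,e_1,\dots,e_4$. Latin indices run from $1$ to $4$, and $H_{ij}=H_{ij}(\omega)=A_{0i0j}$. Write
\[
(H\wedge\delta)_{\alpha\beta\mu\nu}=H_{\alpha\mu}\delta_{\beta\nu}+H_{\beta\nu}\delta_{\alpha\mu}-H_{\alpha\nu}\delta_{\beta\mu}-H_{\beta\mu}\delta_{\alpha\nu}.
\]
We split $A$ into three Weyl tensors, $A=A^E+A^B+A^C$. The first is defined by
\[
A^E_{0i0j}=H_{ij},\qquad A^E_{0ijk}=0,\qquad A^E_{ijkl}=-\tfrac12(H\wedge\delta)_{ijkl}.
\]
The second consists of the components of $A$ with exactly one index $0$. It is the part of $A$ that is odd under reflection in $\omega^\perp$. The remainder $A^C$ is a Weyl tensor on $\omega^\perp$.

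The three parts are mutually orthogonal. We have $\sum(H\wedge\delta)_{ijkl}^2=8a$ and $\sum A_{0ijk}^2=w-2a$, with $a$ and $w$ evaluated at $\omega$. Therefore
\begin{equation}\label{norms}
|A^E|^2=6a,\qquad |A^B|^2=4w-8a,\qquad |A^C|^2=|A|^2+2a-4w .
\end{equation}

\section{Linear theory on the neck}\label{linear}

In this section we interpolate between two copies of $h_A$ across a cylindrical neck and estimate the energy of the interpolation. The outcome is Proposition~\ref{model}, which is all that is used later.

\subsection{$D$ on the cylinder}
The substitution $x=e^t\omega$ identifies $\R^5\setminus0$ conformally with $\R\times S^4$, carrying the metric $dt^2+g_{S^4}$. At $(t,\omega)$ we identify the frame $\partial_t,e_1,\dots,e_4$ with $\omega,e_1,\dots,e_4$. For a function $f(t)$ consider the endomorphism
\[
h_{A,f}(t,\omega)=f(t)\,h_A(\omega).
\]
The euclidean tensor $h_A$ is the case $f=e^{2t}$.

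\begin{lemma}\label{cyl}
On the cylinder,
\[
Dh_{A,f}=\frac{f''+5f}{9}\,A^E+\frac{f'}{2}\,A^B+f\,A^C .
\]
\end{lemma}

\begin{proof}
The perturbed metric is $dt^2+g_{S^4}+\tau f(t)h_A(\omega)$. The slices $\{t\}\times S^4$ have second fundamental form $\frac12\tau f'h_A$. Take components in the orthonormal frame $\partial_t$, $(1+\tau fh_A)^{-1/2}e_i$. By the Riccati, Codazzi and Gauss equations, the first variation of the curvature is
\[
f''R_2+f'R_1+fR_0,
\]
where the $R_j$ are algebraic curvature tensors depending only on $A$ and $\omega$. Up to the curvature symmetries, the only non-zero components of $R_2$ are
\[
(R_2)_{0i0j}=-\tfrac12(h_A)_{ij}=\tfrac16H_{ij}.
\]
Those of $R_1$ have exactly one index $0$, and those of $R_0$ have none.

Let $W_j$ be the Weyl part of $R_j$. The Weyl projection commutes with reflection in $\omega^\perp$, so $W_1$ is odd under this reflection and $W_0,W_2$ are even. The Ricci contraction of $R_2$ is $\frac16H$, which is trace-free. Hence
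\[
W_2=R_2-\tfrac1{18}H\wedge\delta=\tfrac19A^E .
\]
Now take $f=e^{2t}$. By \eqref{DhA} and conformal invariance, $Dh_{A,f}=e^{2t}A$ in the cylindrical frame, so $4W_2+2W_1+W_0=A$. Separating the odd and even parts gives $W_1=\frac12A^B$ and $W_0=\frac59A^E+A^C$.
\end{proof}

\subsection{An inequality on the sphere}
Because the energy is not quadratic, the mean values of the quantities \eqref{norms} do not suffice. We also need to bound their oscillation over $S^4$. Let $\av{\cdot}$ denote the average over $S^4$.

\begin{lemma}\label{sphere}
Suppose $|A|=1$. There are spherical harmonics $Y_2$ and $Y_4$, of degrees $2$ and $4$, such that on $S^4$
\[
w=\tfrac15+Y_2,\qquad a=\tfrac3{70}+\tfrac13Y_2+Y_4 .
\]
They satisfy
\begin{equation}\label{var}
44\av{Y_4^2}+\tfrac29\av{Y_2^2}\leq\tfrac{48}{1225}.
\end{equation}
\end{lemma}

\begin{proof}
The quadratic form $w$ has trace $|A|^2=1$. Thus $w=\frac15|x|^2+Y_2$, with $Y_2$ a harmonic quadratic polynomial. Differentiating $H$ gives
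\begin{equation}\label{dH}
\partial_\gamma H_{\alpha\beta}=-(b_{\alpha\beta\gamma}+b_{\beta\alpha\gamma}).
\end{equation}
The tensor $b$ is skew in its last two indices and its cyclic sum vanishes. Contracting the cyclic sum with $b$ shows that $\sum b_{\alpha\beta\gamma}b_{\beta\alpha\gamma}=\frac12w$, whence $|\partial H|^2=3w$. As $H$ is harmonic, $\Delta a=6w$, where $\Delta=\sum\partial_\alpha^2$. In $\R^5$ we have $\Delta|x|^4=28|x|^2$ and $\Delta(|x|^2Y_2)=18Y_2$. So the quartic
\[
Y_4=a-\tfrac3{70}|x|^4-\tfrac13|x|^2Y_2
\]
is harmonic, which proves the first assertion.

Let $\nabla$ be the gradient on $S^4$. At a point $\omega$ choose the frame so that $\nabla a$ is a multiple of $e_1$. By \eqref{dH}, $\partial_1a=-4\sum_{i,j}H_{ij}b_{ij1}$. The Cauchy--Schwarz inequality and the skew symmetry of $b$ give
\[
|\nabla a|^2\leq16a\sum_{i,j}b_{ij1}^2\leq 8a\sum_{i,j,k}b_{ijk}^2=8a(w-2a).
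\]
We average this inequality. The eigenvalues belonging to $Y_2$ and $Y_4$ are $10$ and $28$, and $w-2a=\frac4{35}+\frac13Y_2-2Y_4$. Harmonics of different degrees are orthogonal, so
\[
\tfrac{10}9\av{Y_2^2}+28\av{Y_4^2}\leq 8\Big(\tfrac3{70}\cdot\tfrac4{35}+\tfrac19\av{Y_2^2}-2\av{Y_4^2}\Big).
\]
This is \eqref{var}.
\end{proof}

\subsection{The main estimate}
The integral of $|Dh_A|^{5/2}$ over the ball of radius $e^T$ is $v\,e^{5T}|A|^{5/2}$. We now show that half of a suitable neck carries less.

\begin{propn}\label{mainest}
There exist $T>0$ and a smooth even function $f:\R\to\R$, equal to $e^{2t}$ for $t\geq T$, such that
\[
\int_{[0,T]\times S^4}|Dh_{A,f}|^{5/2}\leq v\big(e^{5T}-\tfrac1{12}\big)|A|^{5/2}
\]
for every algebraic Weyl tensor $A$.
\end{propn}

\begin{proof}
We may assume that $|A|=1$. For a $C^2$ function $f$ on $[0,\infty)$ put
\[
G=e^{-4t}|Dh_{A,f}|^2,\qquad J(f,A)=5\int_0^\infty e^{5t}\big(\av{G^{5/4}}-1\big)\,dt .
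\]
If $f=e^{2t}$ for $t\geq T$, then $G=1$ there, and the integral in the statement equals $v(e^{5T}-1+J)$. So we must arrange that $J\leq\frac{11}{12}$.

We begin with the trial function
\[
f_0(t)=e^{2t}+\tfrac25e^{-5t},
\]
which has $f_0'(0)=0$. Put $s=e^{-7t}$. By Lemma~\ref{cyl} and \eqref{norms},
\[
G=6a\big(1+\tfrac43s\big)^2+(4w-8a)(1-s)^2+(1+2a-4w)\big(1+\tfrac25s\big)^2 .
\]
Substituting for $a$ and $w$ from Lemma~\ref{sphere}, we find
\begin{equation}\label{G}
G-1=\tfrac{24}{25}s^2+\tfrac{196}{45}s^2\,Y_2+\big(\tfrac{168}5s+\tfrac{224}{75}s^2\big)Y_4 .
\end{equation}
The inequality of the arithmetic and geometric means gives
\[
G^{5/4}\leq\tfrac34G+\tfrac14G^2=1+\tfrac54(G-1)+\tfrac14(G-1)^2 .
\]
Since $5\int_0^\infty e^{5t}s^k\,dt=5/(7k-5)$, it follows from \eqref{G} that
\[
J(f_0,A)\leq\tfrac54\cdot\tfrac{24}{25}\cdot\tfrac59+\tfrac14\big(C_0+C_2\av{Y_2^2}+C_4\av{Y_4^2}\big),
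\]
where
\begin{align*}
C_0&=\big(\tfrac{24}{25}\big)^2\cdot\tfrac5{23}<0.21,\\
C_2&=\big(\tfrac{196}{45}\big)^2\cdot\tfrac5{23}<4.13<19\cdot\tfrac29,\\
C_4&=\big(\tfrac{168}5\big)^2\cdot\tfrac59+2\cdot\tfrac{168}5\cdot\tfrac{224}{75}\cdot\tfrac5{16}+\big(\tfrac{224}{75}\big)^2\cdot\tfrac5{23}<692<19\cdot44 .
\end{align*}
By \eqref{var}, $C_2\av{Y_2^2}+C_4\av{Y_4^2}\leq19\cdot\frac{48}{1225}<0.75$. Therefore
\begin{equation}\label{J0}
J(f_0,A)<\tfrac23+\tfrac14(0.96)=\tfrac{11}{12}-\tfrac1{100}.
\end{equation}

It remains to adjust $f_0$ at both ends. Let $\beta$ be a smooth function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, and put
\[
f_T(t)=e^{2t}+\tfrac25\beta(t-T)e^{-5t}.
\]
For both $f_0$ and $f_T$ we have $G-1=O(e^{-7t})$, uniformly in $A$ and $T$. Hence $J(f_T,A)-J(f_0,A)=O(e^{-2T})$. Fix $T>2$ so that this difference is less than $\frac1{200}$.

As $f_T'(0)=0$, the even function $f_T(|t|)$ is of class $C^2$. We can approximate it in $C^2$ by smooth even functions which agree with it for $|t|\geq1$. By Lemma~\ref{cyl}, a sufficiently close approximation changes $J$ by less than $\frac1{200}$ for all unit $A$. In view of \eqref{J0}, it has the required properties.
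\end{proof}

\subsection{The model handle}\label{handle}
Fix $T$ and $f$ as in Proposition~\ref{mainest}. Put $R=e^T$ and $L=5R$, and let $c_\pm=(\pm2R,0,0,0,0)$. Delete from $\overline B_L$ the open unit balls about $c_+$ and $c_-$, and identify $c_++\omega$ with $c_--\omega$ for each $\omega\in S^4$. Call the result $Z$.

The two annuli $\{1\leq|x-c_\pm|\leq R\}$ join to form a neck $[-T,T]\times S^4$, with coordinates
\begin{equation}\label{neck}
x=c_++e^t\omega\quad(t\geq0),\qquad x=c_--e^{-t}\omega\quad(t\leq0).
\end{equation}
These define the smooth structure of $Z$ along the join. On each half of the neck $\delta$ is conformal to $dt^2+g_{S^4}$. So $Z$ has a smooth conformally flat metric $g_Z$, conformal to $\delta$ away from the join and equal to $\delta$ near $\partial Z$.

The gluing is modelled on the map $x\mapsto-x/|x|^2$, which preserves the orientation of $\R^5$. Thus $Z$ is the interior connected sum $\overline B_L\,\sharp\,(S^1\times S^4)$.

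\begin{propn}\label{model}
For each algebraic Weyl tensor $A$ there is a smooth symmetric endomorphism $h$ of $TZ$, equal to $h_A$ near $\partial Z$, such that
\[
\int_Z|Dh|^{5/2}\leq v\big(L^5-\tfrac16\big)|A|^{5/2}.
\]
\end{propn}

\begin{proof}
The tensors $h_A(x-c_\pm)-h_A(x)$ have components of degree at most one in $x$. Any such symmetric tensor $k_{\alpha\beta}+k_{\alpha\beta\gamma}x^\gamma$ equals $\mathcal L_\xi\delta$ for
\[
\xi_\alpha=\tfrac12k_{\alpha\beta}x^\beta+\tfrac14(k_{\alpha\beta\gamma}+k_{\alpha\gamma\beta}-k_{\beta\gamma\alpha})x^\beta x^\gamma .
\]
Let $\xi_\pm$ be the two vector fields obtained in this way. Choose cut-off functions $\chi_\pm$, compactly supported in $\{|x-c_\pm|<2R\}$ and equal to $1$ near $\{|x-c_\pm|\leq R\}$. Their supports are disjoint and lie in $B_{4R}$. The tensor
\[
h'=h_A+\mathcal L_{\chi_+\xi_++\chi_-\xi_-}\delta
\]
satisfies $Dh'=A$. It equals $h_A(x-c_\pm)$ near $\{|x-c_\pm|\leq R\}$, and equals $h_A$ outside $B_{4R}$.

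Define $h=h'$ off the neck and $h=h_{A,f}$ on it. Since $f=e^{2|t|}$ for $|t|\geq T$ and $h_A$ is invariant under the antipodal map, \eqref{neck} shows that the two definitions fit smoothly at both ends. The complement of the neck contributes $v(L^5-2R^5)|A|^{5/2}$ to the integral. By Proposition~\ref{mainest} and the evenness of $f$, each half of the neck contributes at most $v(R^5-\frac1{12})|A|^{5/2}$.
\end{proof}

\section{Surgery on a circle}\label{surgery}

This section provides the means of cancelling the handle. It is independent of \S\ref{linear}.

\begin{propn}\label{surg}
Let $U\cong S^1\times D^4$ be a closed tube in the interior of a compact Riemannian $5$-manifold $(X,g)$, and let $X'$ be obtained by replacing $U$ with $D^2\times S^3$. For every $\ve>0$ there is a metric $g'$ on $X'$, equal to $g$ on $X\setminus U$, with $\E(g')<\E(g)+\ve$.
\end{propn}

The proof occupies the next three subsections.

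\subsection{Flattening the tube}
Let $\ell$ be the length of the core circle, and use coordinates $(\theta,y)\in(\R/\ell\Z)\times D^4$ on $U$. Put $\rho=|y|$ and $g_0=d\theta^2+|dy|^2$. After an isotopy supported in the interior of $U$, we may assume that the coordinate vector fields are $g$-orthonormal along the core. Then $k=g-g_0$ is $O(\rho)$, and its first two derivatives are bounded.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For small $r>0$, replace $g$ on $U$ by $g_0+\chi(\rho/r)k$. The change takes place in a region of volume $O(r^4)$, where the new curvature is $O(r^{-1})$. So the energy rises by at most $O(r^{3/2})$. Fix $r$ so that the rise is less than $\ve/2$.

\subsection{Inserting a hyperbolic surface}
On $\{0<\rho\leq r\}$ the metric is now conformal to
\begin{equation}\label{hyp}
\rho^{-2}g_0=\frac{d\theta^2+d\rho^2}{\rho^2}+g_{S^3}.
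\end{equation}
In particular, the product of any hyperbolic surface with the unit $3$-sphere is conformally flat. The first term of \eqref{hyp}, extended to all $\rho\geq r/2$, is a hyperbolic cusp bounded by a horocycle of length $2\ell/r$. We complete it to a planar surface of finite area as follows.

The complete hyperbolic metric on $\C\setminus\{0,1\}$ has three disjoint cusps bounded by horocycles of length $1$. Pull it back by $z\mapsto z^N$ to
\[
\Sigma=\{z\in\C: z\neq0,\ z^N\neq1\}.
\]
The cusp at $\infty$ lifts to a single cusp, bounded by a horocycle of length $N$. Fix $N>2\ell/r$. Then this cusp contains an isometric copy of $\{\rho\geq r/2\}$.

Let $\Sigma'$ be the complement in $\Sigma$ of $\{\rho>r\}$. It is a closed disc with $N+1$ punctures, and $\{r/2\leq\rho\leq r\}$ is a collar of its boundary. Remove $\{\rho<r/2\}$ from $X$ and attach $\Sigma'\times S^3$, identifying the two copies of $\{r/2\leq\rho\leq r\}\times S^3$ by the identity. By \eqref{hyp} the conformal structures agree there, and the new piece has zero energy.

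The resulting manifold is $X'$ with $N+1$ spheres $\{\mathrm{point}\}\times S^3$ deleted. Each of its ends is the product of a hyperbolic cusp with $S^3$.

\subsection{Closing the cusps}
It suffices to show that each end can be closed up to $D^2\times S^3$, respecting the product decomposition, with arbitrarily small energy.

For every small $\eta>0$, a neighbourhood of infinity in the end is isometric to
\[
du^2+\eta^2e^{-2u}d\phi^2+\sigma_1^2+\sigma_2^2+\sigma_3^2,\qquad u\geq0,\quad\phi\in\R/\Z,
\]
where the $\sigma_i$ form a left-invariant orthonormal coframe of $S^3$. Fix a smooth function $p:[0,\infty)\to(0,1]$ which equals $e^{-u}$ near $0$ and is constant for $u\geq1$. For $m>0$ choose a smooth function $\zeta:[0,m+2]\to[0,1]$ which vanishes near the endpoints, equals $1$ on $[1,m+1]$, and has $|\zeta'|\leq2$. Put $q(u)=\exp(-\int_0^u\zeta)$. Then
\[
q\leq1,\qquad |q'/q|\leq1,\qquad|q''/q|\leq3,\qquad\int_0^{m+2}q\,du\leq3,\qquad q(m+2)\leq e^{-m}.
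\]
On $\{0\leq u\leq m+2\}$ use the metric
\[
du^2+\eta^2p^2d\phi^2+q^2\sigma_1^2+\sigma_2^2+\sigma_3^2 .
\]
In the obvious orthonormal frame, its curvature components are fixed linear combinations of
\[
1,\quad q^2,\quad q',\quad q''/q,\quad p''/p,\quad p'q'/(pq).
\]
They are therefore bounded independently of $\eta$ and $m$. The volume is at most $3\eta\operatorname{vol}(S^3)$. So this region has energy at most $C\eta$, with $C$ independent of $\eta$ and $m$.

Near $u=m+2$ the metric is the product of a flat cylinder, of circumference $\eta p(1)$, with the Berger sphere $q(m+2)^2\sigma_1^2+\sigma_2^2+\sigma_3^2$. Cap off the cylinder by a smooth Riemannian disc, chosen independently of $m$, and take its product with this Berger sphere. The curvature of the cap is bounded in terms of $\eta$ alone, and its volume is proportional to $q(m+2)$. Its energy is thus at most $C(\eta)e^{-m}$.

Now choose first $\eta$ and then $m$ so that $(N+1)(C\eta+C(\eta)e^{-m})<\ve/2$. We obtain a conformal structure on $X'$ of energy less than $\E(g)+\ve$, and we choose a representative equal to $g$ on $X\setminus U$. This proves Proposition~\ref{surg}. \qed

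\section{Nonlinear theory}\label{nonlinear}

We now pass from the model to an arbitrary compact Riemannian $5$-manifold $(X,g)$, possibly with boundary. Its geodesic balls are denoted by $B(p,r)$. With $L$ as in \S\ref{handle}, put
\[
\kappa=\tfrac18(6L)^{-5}.
\]
This is an absolute constant.

\subsection{Lowering the energy near a point}

\begin{propn}\label{local}
Let $p$ be an interior point of $X$ with $W(p)\neq0$. For every sufficiently small $r>0$ there is a smooth metric $g'$ on $X$, equal to $g$ outside a compact subset of $B(p,r)$, such that
\[
\E(g')\leq\E(g)-\kappa\,\E(g;B(p,3r)).
\]
\end{propn}

\begin{proof}
Choose a function $\varphi$ with $\varphi(p)=0$ and $d\varphi(p)=0$, whose Hessian at $p$ is the Schouten tensor of $g$. Then $\hat g=e^{2\varphi}g$ has zero Ricci tensor at $p$, so its curvature there is $A=W(p)$.

Put $\lambda=r/(2L)$ and write normal coordinates for $\hat g$ at $p$ as $\lambda x$. For small $r$ the coordinate ball $\{|x|\leq L\}$ lies in $B(p,r)$. We denote it by $\overline B_L$. On it,
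\[
\lambda^{-2}\hat g=\delta+\lambda^2h_A+\lambda^3k_\lambda,
\]
where $k_\lambda$ is bounded in $C^2$ as $\lambda\to0$. Set $e_\lambda=\lambda^5v|A|^{5/2}$. By continuity of $W$,
\begin{equation}\label{old}
\E(g;\overline B_L)=\big(L^5+o(1)\big)e_\lambda,\qquad \kappa\,\E(g;B(p,3r))=\big(\tfrac18+o(1)\big)e_\lambda .
\end{equation}

Let $h$ be given by Proposition~\ref{model}. Let $\psi$ be a cut-off function on $Z$ which is $1$ near $\partial Z$ and is supported in $\{|x|>4R\}$. For small $\lambda$,
\[
g^\lambda=(g_Z)_{\lambda^2h+\lambda^3\psi k_\lambda}
\]
is a smooth metric on $Z$, and it agrees with $\lambda^{-2}\hat g$ near $\partial Z$. By \eqref{expand} and Proposition~\ref{model},
\begin{equation}\label{new}
\E(g^\lambda;Z)\leq\big(L^5-\tfrac16+o(1)\big)e_\lambda .
\end{equation}
Since $\frac16>\frac18$, comparison of \eqref{old} and \eqref{new} gives, for all small $r$,
\begin{equation}\label{strict}
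\E(g^\lambda;Z)<\E(g;\overline B_L)-\kappa\,\E(g;B(p,3r)).
\end{equation}

Fix such an $r$. Surgery on $S^1\times\{\mathrm{point}\}\subset S^1\times S^4$, with the product framing, gives $(S^1\times D^4)\cup(D^2\times S^3)=S^5$. The same surgery in the interior of $Z=\overline B_L\,\sharp\,(S^1\times S^4)$ therefore gives a manifold diffeomorphic to $\overline B_L$, by a diffeomorphism which is the identity near the boundary.

Apply Proposition~\ref{surg} to $(Z,g^\lambda)$, with $\ve$ equal to the difference between the two sides of \eqref{strict}. We obtain a metric on $\overline B_L$ which is conformal to $g$ near the boundary, and whose energy is less than the right-hand side of \eqref{strict}. Rescale it conformally so that it equals $g$ near the boundary, and extend it by $g$ over the rest of $X$.
\end{proof}

\subsection{Lowering the total energy}

\begin{propn}\label{global}
There is a smooth metric $g'$ on $X$, equal to $g$ near $\partial X$, with $\E(g')\leq(1-\kappa/2)\,\E(g)$.
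\end{propn}

\begin{proof}
We may assume that $\E(g)>0$. Choose a compact set $K$ in the interior of $X$, on which $W$ has no zeros, such that $\E(g;K)\geq\frac12\E(g)$. Cover $K$ by finitely many balls in the interior of $X$ to which Proposition~\ref{local} applies.

By Vitali's covering lemma there is a disjoint subfamily $B(p_i,r_i)$ such that the balls $B(p_i,3r_i)$ cover $K$. The modifications in the $B(p_i,r_i)$ have disjoint supports, so they can be made simultaneously. Together they lower the energy by at least
\[
\kappa\sum_i\E(g;B(p_i,3r_i))\geq\kappa\,\E(g;K)\geq\tfrac12\kappa\,\E(g).\qedhere
\]
\end{proof}

\section{Main theorems}\label{main}

\subsection{The infimum of the energy}

\begin{result}\label{A}
Let $(X,g)$ be a compact Riemannian $5$-manifold, with or without boundary, and let $\ve>0$. There is a smooth metric $g'$ on $X$, equal to $g$ in a neighbourhood of $\partial X$, such that
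\[
\int_X|W(g')|^{5/2}\,dv_{g'}<\ve .
\]
\end{result}

\begin{proof}
The constant $\kappa$ does not depend on the metric. Applying Proposition~\ref{global} $j$ times gives a smooth metric, equal to $g$ near $\partial X$, of energy at most $(1-\kappa/2)^j\E(g)$. Take $j$ large.
\end{proof}

The case of empty boundary answers Kobayashi's question in dimension five.

\begin{result}\label{B}
Every closed $5$-manifold $X$ has $\nu(X)=0$. The infimum is attained if and only if $X$ admits a conformally flat metric. In particular, $S^5$ is the only closed simply connected $5$-manifold on which the Weyl energy has a minimizer.
\end{result}

\begin{proof}
The first statement is contained in Theorem~\ref{A}. It shows that the minimizers are exactly the metrics with $W=0$. The last statement follows from Kuiper's theorem \cite{Ku} that a closed simply connected conformally flat manifold is conformally diffeomorphic to the round sphere.
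\end{proof}

\subsection{Pointwise and non-compact versions}

\begin{result}\label{C}
Let $X$ be a connected $5$-manifold without boundary, and let $\ve>0$.
\begin{itemize}
\item[(i)] If $X$ is compact, it has a metric of unit volume with $\sup_X|W|<\ve$.
\item[(ii)] If $X$ is not compact, it has a complete metric with $\E<\ve$.
\end{itemize}
\end{result}

\begin{proof}
(i) For a metric $g$ and a constant $\eta>0$, put $\tilde g=(|W(g)|^2+\eta^2)^{1/2}g$. Then $|W(\tilde g)|_{\tilde g}\leq1$, and the volume
\[
V=\int_X\big(|W(g)|^2+\eta^2\big)^{5/4}dv_g
\]
of $\tilde g$ tends to $\E(g)$ as $\eta\to0$. The metric $V^{-2/5}\tilde g$ has unit volume and satisfies $|W|\leq V^{2/5}$. By Theorem~\ref{B}, $V$ can be made arbitrarily small.

(ii) Choose any metric on $X$, and cut $X$ along regular level sets of a proper function into compact pieces $X_1,X_2,\dots$. Apply Theorem~\ref{A} to $X_j$ with $2^{-j}\ve$ in place of $\ve$. The metric is unchanged near the cuts, so the new metrics fit together, and their total energy is less than $\ve$. Finally, every conformal class contains a complete metric \cite{NO}.
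\end{proof}

\subsubsection{Remark}
The argument depends on the dimension chiefly through the numerical inequality \eqref{J0}. In dimension $n$ the function $G^{5/4}$ is replaced by $G^{n/4}$, whose greater convexity makes the neck more expensive. We have not proved an analogue of Proposition~\ref{mainest} for any $n\geq6$. The direct analogue of Theorem~\ref{B} is false when $n$ is a multiple of four, because of the Pontryagin numbers.

\end{document}
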